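\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dep}{\mathsf{D}}

\title[Barriers and creep for directed polymers]{Energy barriers and the creep law for directed polymers in dimension $1+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the heat-bath dynamics of a directed polymer of length $N$ in a random environment in dimension $1+1$. For the log-gamma environment, at every temperature, we prove three predictions from the theory of domain walls in disordered magnets. The logarithm of the mixing time is of order $N^{1/3}$, and after rescaling it converges in law to a functional of the directed landscape. A macroscopic droplet lives for a time $\exp(N^{1/4+o(1)})$, which is the $(\log t)^4$ law of Huse and Henley. Under a polynomially small force $f$ the polymer crosses the sample at mean velocity $\exp(-f^{-1/4+o(1)})$, which is the creep law. We deduce these results from a theorem for general environments: under hypotheses that concern only the equilibrium free energy, the barrier exponent equals the fluctuation exponent $\chi$, and the creep exponent is $2\chi/(3-\chi)$.
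\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
Huse and Henley \cite{HH} proposed the directed polymer as a description of a domain wall in a two-dimensional magnet with impurities. They asked how rough such a wall is at equilibrium, and how fast it moves. The first question has been the subject of a large mathematical literature (see \cite{Co}). This paper is about the second.

A {\sl site} is a point $(i,x)\in\Z^2$ with $i+x$ even. We call $i$ its column and $x$ its height. The environment is an i.i.d.\ field $\go$ indexed by the sites. Its law, and the corresponding expectation, are denoted by $Q$. The inverse temperature is absorbed in $\go$, and we always assume that $Qe^{c|\go_{0,0}|}<\infty$ for some $c>0$. In the {\sl log-gamma} environment \cite{Sep}, $e^{-\go_{0,0}}$ has the Gamma distribution with shape parameter $\theta>0$, and $\theta$ plays the role of the temperature.

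A {\sl window} is a pair of sites $u=(i,x)$, $v=(i+n,y)$ with length $n\ge1$ and slope $s(u,v):=(y-x)/n\in[-1,1]$. Its {\sl chord} is the segment joining $u$ to $v$. For a path $S$ from $u$ to $v$ with steps $\pm1$ we put
\begin{equation}
H(S):=\sum_{j=i+1}^{i+n}\go_{j,S_j},\qquad L(u,v):=\log\sum_S e^{H(S)}.
\end{equation}
The polymer measure with driving force $f\ge0$ is the probability on these paths given by
\begin{equation}
\pi^f_{u,v}(S)\ \propto\ \exp\Big(H(S)+f\sum_{j=i+1}^{i+n}S_j\Big).
\end{equation}
We omit $f$ when it is zero. In the {\sl heat-bath dynamics}, each interior column $j$ carries a Poisson clock of rate one. When it rings, $S_j$ is resampled from $\pi^f_{u,v}$ conditionally on the other heights. The mixing time $T^f(u,v)$ is the time needed to be within total variation distance $1/4$ of $\pi^f_{u,v}$ from the worst initial path.

Our system is the window $((0,0),(N,0))$ with $N$ even. We write $\pi_N$ and $T_N$ for its polymer measure and its mixing time when $f=0$. To measure the speed of the polymer, we start the dynamics with force $f$ from the lowest path $S_i(0)=-\min(i,N-i)$ and define
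\begin{equation}
\tau_N(f,y):=\inf\{t\ge0:\ S_{N/2}(t)\ge -y\},\qquad y\ge0.
\end{equation}

\subsection{Strong disorder, barriers and creep}
At equilibrium, disorder is relevant at every temperature in dimensions $1+1$ and $1+2$: the quenched free energy is strictly smaller than the annealed one. This is due to Comets and Vargas \cite{CV} in the first case and to Lacoin \cite{L10} in the second. Lacoin also showed that in dimension $1+1$ the gap is of order $\beta^4$ at small inverse temperature $\beta$, up to a logarithm for non-Gaussian environments. These estimates have since been sharpened \cite{Nak,BL,BCT,BN}. In dimension $1+1$ one expects that $L$ fluctuates on the scale $n^{\chi}$ and the path on the scale $n^{\xi}$, with $\chi=1/3$ and $\xi=2/3$. Sepp\"al\"ainen \cite{Sep} proved this for the log-gamma environment.

Without disorder the dynamics is diffusive, and $T_N$ is of order $N^2\log N$ \cite{W,L16}. With disorder, the physical theory rests on the hypothesis that the barriers between metastable paths of length $n$ have the same order $n^{\chi}$ as the fluctuations of the free energy. It leads to the following predictions, in which $\mu:=\chi/(2-\xi)=1/4$.
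\begin{itemize}
\item[(a)] A wall of length $N$ needs a time $\exp(N^{\chi})$ to equilibrate \cite{HH}.
\item[(b)] A droplet of size $N$, driven by its own curvature, needs a time $\exp(N^{\mu})$ to shrink. Equivalently, domains coarsen like $(\log t)^{1/\mu}=(\log t)^4$ \cite{HH}.
\item[(c)] A wall driven by a small force $f$ creeps at velocity $\exp(-f^{-\mu})$ \cite{IV,Nat}.
\end{itemize}
The exponent $1/4$ in (c) has been measured in magnetic films \cite{Lem}. The scaling of barriers was supported by heuristic and numerical bounds of Mikheev, Drossel and Kardar \cite{MDK}, which leave room for a factor $\sqrt{\log n}$. It has also been disputed: in \cite{PPR}, simulations of coarsening are interpreted in terms of logarithmic barriers and power-law growth. We do not know of an earlier proof of (a), (b) or (c) for a polymer in an i.i.d.\ environment. A barrier is a minimax over sequences of paths, and the exact formulas of solvable models do not compute such quantities.

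\subsection{Presentation of the results}
Below, {\sl with high probability} means with probability tending to one as $N\to\infty$, jointly over the environment and the dynamics, uniformly in $f$ and $y$. Our first result covers (b) and (c) at once.

\begin{theorem}\label{th:creep}
Consider the log-gamma environment with any $\theta>0$. There are constants $a,C>0$ such that the following holds. For $f\in[0,1]$ and $y\in[0,aN]$, set $F:=f+yN^{-2}+N^{-4/3}$. Then, with high probability,
\begin{equation}
e^{-(\log\log N)^3}F^{-1/4}\ \le\ \log\tau_N(f,y)\ \le\ (\log N)^C F^{-1/4}.
\end{equation}
\end{theorem}

Taking $f=0$ and $y=aN$ gives the law of Huse and Henley,
\begin{equation}
\tau_N(0,aN)=\exp\big(N^{1/4+o(1)}\big).
\end{equation}
Taking $y=0$ and $f=N^{-b}$, with any $b\in(0,4/3]$, gives the creep law for the mean velocity of the midpoint,
\begin{equation}
\frac{N/2}{\tau_N(f,0)}=\exp\big(-f^{-1/4+o(1)}\big).
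\end{equation}

For (a) we obtain a limit theorem. Let $E$ be a function on a connected graph, or a continuous function on $\R^d$. Its communication height, and its depth on a set $\cA$, are
\begin{equation}\label{depth}
\Sigma_E(x,x'):=\sup_{\gamma:x\to x'}\min_\gamma E,\qquad
\dep(E,\cA):=\sup_{x,x'\in\cA}\big[E(x)\wedge E(x')-\Sigma_E(x,x')\big].
\end{equation}
Here $\gamma$ ranges over nearest-neighbor, respectively continuous, curves, which are allowed to leave $\cA$. Let $\cL$ be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. For $x\in\R^{k-1}$, with the convention $x_0=x_k=0$, define
\begin{equation}
\cE_k(x):=\sum_{j=1}^k\cL\Big(x_{j-1},\frac{j-1}k;x_j,\frac jk\Big),\qquad
\cB:=\sup_{k\in\{2,4,8,\dots\}}\dep(\cE_k,\R^{k-1}).
\end{equation}
Thus $\cB$ is the depth of the deepest trap of the landscape. Its law has no parameter.

\begin{theorem}\label{th:mix}
Almost surely $0<\cB<\infty$. For the log-gamma environment with any $\theta>0$, there is a constant $\kappa>0$ such that
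\begin{equation}\label{limit}
N^{-1/3}\log T_N\ \longrightarrow\ \kappa\,\cB\qquad\text{in distribution.}
\end{equation}
\end{theorem}

In particular the barriers carry no logarithmic correction. The constant $\kappa$ is the amplitude of the free energy fluctuations, which appears in (H4) below.

Solvability enters the proofs only through a few properties of the free energy. In any environment, superadditivity gives an even concave function $g$ on $[-1,1]$, the limit of $QL(u,v)/n$ along windows of slope $s$, and $QL(u,v)\le ng(s(u,v))$ (see \cite{Co}). For a window of length $n$ we set
\begin{equation}
\Delta(u,v):=L(u,v)-n\,g(s(u,v)).
\end{equation}
Given $\chi\in(0,1/2]$, we consider the following hypotheses, where $s_0\in(0,1)$ and $c,C>0$ are constants.
\begin{itemize}
\item[(H1)] On $[-s_0,s_0]$, $g$ is of class $C^2$ and $g''<0$.
\item[(H2)] $Q\{|\Delta(u,v)|\ge\lambda n^\chi\}\le Ce^{-c\lambda}$ for all $\lambda>0$, whenever $|s(u,v)|\le s_0$.
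\item[(H3)] $Q\{\Delta(u,v)\ge cn^\chi\}\ge c$ whenever $|s(u,v)|\le s_0$ and $n\ge C$.
\item[(H4)] $\chi=1/3$, and there are $\kappa,\kappa'>0$ such that, with arguments rounded to sites,
\[
\kappa^{-1}N^{-1/3}\Big[L\big((tN,\kappa'xN^{2/3}),(t'N,\kappa'x'N^{2/3})\big)-(t'-t)Ng(0)\Big]
\]
converges in law to $\cL(x,t;x',t')$, locally uniformly on $\{t<t'\}$.
\end{itemize}

\begin{theorem}\label{th:gen}
Assume {\rm (H1)--(H3)}, and set $\xi:=\frac{1+\chi}2$ and $\mu:=\frac{\chi}{2-\xi}=\frac{2\chi}{3-\chi}$.
\begin{itemize}
\item[(i)] For $f\in[0,1]$ and $y\in[0,s_0N/40]$, set $F:=f+yN^{-2}+N^{\xi-2}$. There is a constant $C$ such that, with high probability,
\begin{equation}\label{main}
e^{-(\log\log N)^3}F^{-\mu}\ \le\ \log\tau_N(f,y)\ \le\ (\log N)^C F^{-\mu}.
\end{equation}
\item[(ii)] The sequence $N^{-\chi}\log T_N$ is tight, and it exceeds $e^{-(\log\log N)^3}$ with high probability.
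\item[(iii)] If {\rm (H4)} also holds, then $0<\cB<\infty$ almost surely and \eqref{limit} holds.
\end{itemize}
\end{theorem}

Theorems \ref{th:creep} and \ref{th:mix} follow, because the log-gamma environment satisfies the four hypotheses with $\chi=1/3$. Indeed, by \cite{Sep},
\[
g(s)=\min_{0<\rho<\theta}\Big[-\frac{1+s}2\Psi(\rho)-\frac{1-s}2\Psi(\theta-\rho)\Big],
\]
where $\Psi$ is the digamma function, and this gives (H1). By \cite[Section 3]{BSS}, both tails of $n^{-1/3}\Delta$ at level $\lambda\ge1$ are at most $C\exp(-c\min(\lambda^{3/2},\lambda n^{1/3}))$, uniformly for slopes in compact subsets of $(-1,1)$. This gives (H2). By \cite{BCD}, for such slopes $n^{-1/3}\Delta$ is asymptotically a positive multiple of a GUE Tracy--Widom variable, which gives (H3). Finally, (H4) is the main result of Zhang's preprint \cite{Z}, written in rotated coordinates. It is used only for (iii).

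\begin{rem}\rm
Hypotheses (H1)--(H4) are expected for all non-degenerate environments with exponential moments, but we can verify them only in the log-gamma case. Also, our creep law concerns samples which are not extremely large compared to $1/f$. We do not treat the stationary velocity of an infinite line, which is sensitive to very rare obstacles.
\end{rem}

\subsection{Organization of the paper}
Section \ref{prelim} collects monotonicity properties and equilibrium estimates.

Section \ref{upper} proves the upper bound in \eqref{main}. We push the polymer up by updating blocks on which the force, or the curvature, beats the disorder. The mixing time of the blocks is bounded by an induction on their length. The use of censoring and of moving curved profiles is inspired by the work of Caputo, Martinelli and Toninelli \cite{CMT} on homogeneous interfaces.

Section \ref{lower} proves the lower bound. We construct a sparse ceiling that the polymer is very unlikely to touch, whatever it does underneath. It plays at positive temperature the role that stationary supersolutions play for pinning at zero temperature \cite{DDS}.

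Section \ref{sharp} proves the limit theorem. We identify $\log T_N$ with the depth of a coarse-grained energy, in the spirit of \cite{HS}, and we show that refining the coarse graining changes this depth by a summable amount. The dyadic construction used there is related to the algorithm of \cite{MDK}. Sections \ref{lower} and \ref{sharp} can be read independently.

\section{Some preliminary computations}\label{prelim}

From now on we assume (H1)--(H3). The letters $c,C$ denote positive constants that depend only on the law of $\go$ and may change from line to line. The size $N$ is large, and
\begin{equation}
\ell:=\log N,\qquad w(n):=\ell^4n^\xi,\qquad W(n):=\ell^6n^\xi.
\end{equation}
We often use that $2\xi-1=\chi$ and $\xi\le3/4$.

\subsection{Monotonicity and censoring}
The conditional law of $S_j$ is stochastically increasing in $S_{j-1}$, $S_{j+1}$ and $f$. By using the same clocks and the same uniform variables, one can therefore couple the dynamics so that they are monotone in the initial path, in the heights of the end points, and in the force.

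We also need a static version. Let $(u,v)$ and $(u',v')$ be windows over the same columns, with $u$ below $u'$ and $v$ below $v'$ (in the weak sense). For any column $i$ and $x'<x$,
\begin{equation}\label{switch}
\pi^f_{u,v}(S_i=x)\,\pi^f_{u',v'}(S_i=x')\le\pi^f_{u,v}(S_i=x')\,\pi^f_{u',v'}(S_i=x).
\end{equation}
Indeed, two paths counted on the left meet both before and after column $i$. Exchanging them between the two meetings closest to $i$ is a weight-preserving injection.

A {\sl schedule} prescribes which columns may be updated at each time. It may depend on $\go$ and on auxiliary randomness, but not on the evolution of the path. The censoring inequality of Peres and Winkler \cite{PW} applies to monotone heat-bath dynamics. It states that, starting from the lowest path, the law at a given time under any schedule is stochastically below the law for the full dynamics. Starting from the highest path, it is above.

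To {\sl update the block $[i,i']$ for a time $\Theta$} means to allow only the columns strictly between $i$ and $i'$ during that time. If the window formed by the current values of $S_i$ and $S_{i'}$ has mixing time at most $\Theta/N$, then the outcome is within $2^{-N}$ of the polymer measure of that window in total variation.

\begin{lemma}\label{doeblin}
Let $(u,v)$ have length at most $N$. Suppose that, for some schedule of duration $t$, the final laws obtained from any two initial paths are at distance at most $1-q$. Then $T^f(u,v)\le4\ell t/q$.
\end{lemma}

\begin{proof}
Repeat the schedule $\lceil3\ell/q\rceil$ times independently. The laws obtained from the highest and the lowest path are then at distance at most $N^{-3}$, so the expectations of $\sum_jS_j$ differ by at most $1/N$. By censoring, the same bound holds for the full dynamics. In the monotone coupling, all initial paths have thus coalesced with probability at least $1-1/N$.
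\end{proof}

\subsection{Uniform bounds on the free energy}
By (H1) and concavity, for $|s|\le s_0/2$,
\begin{equation}\label{curv}
g(s')-g(s)-g'(s)(s'-s)\ \begin{cases}\le-c(s'-s)^2&\text{if }|s'|\le1,\\ \ge-C(s'-s)^2&\text{if }|s'|\le s_0.\end{cases}
\end{equation}
When \eqref{curv} is summed along a broken line of overall slope $s$, the linear terms cancel.

Let $\cG_N$ be the event that all sites $z$ and all windows $(u,v)$ in $[0,N]\times[-N^3,N^3]$ satisfy the following, where $n$ is the length of the window:
\begin{equation}\label{good}
|\go_z|\le\ell^2,\qquad\Delta(u,v)\le\ell^3\sqrt n,\qquad|\Delta(u,v)|\le\ell^2n^\chi\ \text{ if }|s(u,v)|\le s_0.
\end{equation}
Statements made on $\cG_N$ concern windows with end points in $[0,N]\times[-N^2,N^2]$.

\begin{lemma}\label{GN}
We have $Q(\cG_N^c)\le e^{-c\ell^2}$.
\end{lemma}

\begin{proof}
There are polynomially many conditions. The first and third ones are controlled by the exponential moment and by (H2). For the second, let $\bar L$ be the free energy in the environment $\go\mathbf 1_{\{|\go|\le\ell^2\}}$. It equals $L$ outside an event of probability $e^{-c\ell^2}$, and $Q\bar L\le QL+1\le ng(s)+1$. Changing one column changes $\bar L$ by at most $2\ell^2$, so Azuma's inequality concludes the proof.
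\end{proof}

The next lemma avoids the logarithms. Its proof is the chaining argument of \cite{BSiS}.

\begin{lemma}\label{chain}
Let $(u_0,v_0)$ have length $n\ge C$ and slope $|s|\le s_0/2$. Let $I$ and $I'$ be the sets of sites in the columns of $u_0$ and $v_0$ which are within distance $n^\xi$ of these points. Then
\[
Q\Big\{\max_{u\in I,\,v\in I'}|\Delta(u,v)|\ge\lambda n^\chi\Big\}\le Ce^{-c\lambda}.
\]
\end{lemma}

\begin{proof}
Take $u_0=(0,0)$. Let $n_j:=\lfloor2^{-j}n\rfloor$ for $1\le j\le j_*$, where $j_*$ is the last index for which $n_j$ exceeds a large constant. Let $z_1$ be a site of column $n_1$ closest to the chord. For $j\ge2$, fix a net of sites of mesh $2\lceil n_j^\xi\rceil$ in column $n_j$, and let $z_j$ be its point closest to the line of slope $s$ through $u$. We join $u$ to $z_1$ through $z_{j_*},\dots,z_2$, and we join $z_1$ to $v$ in the symmetric way.

A link of generation $j$ has length of order $n_j$ and slope $s+O(n_j^{\xi-1})$. As $u$ and $v$ vary, there are at most $C2^j$ such links. By (H2), with probability $1-Ce^{-c\lambda}$ all of them satisfy $\Delta\ge-(\lambda+Cj)n_j^\chi$, for all $j$. Superadditivity of $L$ and \eqref{curv} then give $\Delta(u,v)\ge-C(\lambda+1)n^\chi$ for all $u,v$.

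For the other bound, set $u':=2u_0-v_0$ and $v':=2v_0-u_0$. Superadditivity and \eqref{curv} give
\[
\Delta(u,v)\le\Delta(u',v')-\Delta(u',u)-\Delta(v,v')+Cn^\chi.
\]
We apply (H2) to the first term, and the bound just proved to the next two.
\end{proof}

\subsection{The polymer in a window}
In this subsection we fix a window $(u,v)$ of length $n$ and slope $s$, and we drop it from the notation. Let $d_i$ be the signed height of $S_i$ above the chord, $\|S\|:=\max_i|d_i|$ and $A:=\sum_id_i$. Then $\pi^f$ has density $e^{fA}/\pi(e^{fA})$ with respect to $\pi$. A column is {\sl central} if it is at distance at least $n/4$ from both ends.

\begin{lemma}\label{conf}
On $\cG_N$, the following holds if $|s|\le s_0/2$.
\begin{itemize}
\item[(i)] $\pi(\|S\|\ge y)\le e^{-cy^2/n}$ for all $y\ge w(n)$.
\item[(ii)] $|\log\pi(e^{fA})|\le Cfn\,(w(n)+fn^2)+1$ for all $f\ge0$.
\item[(iii)] If $fn^2\le\ell w(n)$, then $\pi^f(\|S\|\ge W(n))\le e^{-\ell^2}$.
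\item[(iv)] If moreover $|s|\le s_0/4$ and $n\ge\ell^{90}$, then $\pi^f(z\in S)\ge\exp(-\ell^{17}n^\chi)$ for every site $z$ in a central column within distance $\ell^8n^\xi$ of the chord.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z$ be a site at height $d$ above the chord, which cuts the window into lengths $n_1$ and $n_2$. By \eqref{curv},
\[
\log\pi(z\in S)\le-cd^2/n_1-cd^2/n_2+\Delta(u,z)+\Delta(z,v)-\Delta(u,v).
\]
If $|s(u,z)|\le s_0$, then $\Delta(u,z)\le\ell^2n^\chi$. Otherwise $|d|\ge s_0n_1/2$, so that
\[
\Delta(u,z)\le\ell^3\sqrt{n_1}\le\tfrac c2\,d^2/n_1+C\ell^6.
\]
The same applies to $(z,v)$. Hence $\log\pi(z\in S)\le-cd^2/n+C\ell^6n^\chi$. Since $w(n)^2/n=\ell^8n^\chi$, a union bound gives (i).

We have $|A|\le n\|S\|$, so (i) gives $\pi(e^{fA})\ge\frac12e^{-fnw(n)}$. With $y_0:=w(n)+Cfn^2$ it also gives
\[
\pi(e^{fA})\le e^{fny_0}+\int_{y_0}^\infty fn\,e^{fny-cy^2/n}\,{\rm d}y\le e^{fny_0}+1.
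\]
This proves (ii). When $fn^2\le\ell w(n)$, the bound in (ii) is at most $C\ell^{10}n^\chi$, also for the force $2f$. By Cauchy--Schwarz, $\pi^f(\|S\|\ge W(n))\le\exp(C\ell^{10}n^\chi-c\ell^{12}n^\chi)$, which proves (iii).

In (iv), the windows $(u,z)$ and $(z,v)$ have slopes at most $s_0/2$ in absolute value. Hence $\pi(z\in S)\ge\exp(-C\ell^{16}n^\chi)$ by \eqref{curv} and \eqref{good}. Given $z\in S$, (i) shows that $\|S\|\le2\ell^8n^\xi$ with probability at least $1/2$, and then $f|A|\le2\ell^{13}n^\chi$. We conclude with (ii).
\end{proof}

When the force is slightly larger than $n^{\xi-2}$, it lifts the polymer above the chord.

\begin{lemma}\label{push}
On $\cG_N$, suppose that $|s|\le s_0/4$, $n\ge\ell^{90}$ and $\ell^{1/2}w(n)\le fn^2\le\ell w(n)$. Then $\pi^f(d_i\le1)\le2e^{-\ell^2}$ for every central column $i$.
\end{lemma}

\begin{proof}
Let $k$ be a large constant. Cut the window into $k$ cells of lengths $r_j\in[n/(4k),4n/k]$, one of the cuts being at $i$. Let $x=(x_0,\dots,x_k)$ be the heights of a path at the ends of the cells, and let $s_j:=(x_j-x_{j-1})/r_j$. Define
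\[
\Phi(x):=\sum_jr_j\,g(s_j)+f\sum_jr_j\,\frac{x_{j-1}+x_j}2.
\]
Suppose that $x$ is within distance $W(n)$ of the chord. Then $\log\pi^f(x)$ is the sum of $\Phi(x)$, of a term that does not depend on $x$, and of the quantities $\Delta+\log\pi(e^{fA})$ of the $k$ cells. By \eqref{good} and Lemma \ref{conf}(ii), the absolute values of the latter add up to at most
\begin{equation}\label{err}
2k\ell^2n^\chi+Cfn\,w(n)+Ck^{-2}f^2n^3=(Ck^{-2}+o(1))f^2n^3.
\end{equation}

Since $fn\to0$, (H1) provides a real configuration $x^*$ with the prescribed end points such that
\[
g'(s^*_{j+1})-g'(s^*_j)=f(r_j+r_{j+1})/2,\qquad|s_j^*-s|\le Cfn.
\]
It is a critical point of $\Phi$, and it lies within $Cfn^2\le W(n)/2$ of the chord. Rounding it to sites changes $\Phi$ by $O(k)$. We have $s_j^*-s^*_{j+1}\ge cf(r_j+r_{j+1})$. By comparison with a parabola, $x^*$ is at least $cfn^2$ above the chord in column $i$. Therefore, if $x$ has $d_i\le1$, then \eqref{curv} and Cauchy--Schwarz give
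\[
\Phi(x)\le\Phi(x^*)-c\sum_jr_j(s_j-s_j^*)^2\le\Phi(x^*)-cf^2n^3,
\]
where $c$ does not depend on $k$. For large $k$ this loss dominates \eqref{err}. There are at most $N^k$ configurations $x$, and $f^2n^3\ge\ell^9$. Together with Lemma \ref{conf}(iii), this proves the claim.
\end{proof}

\section{Proof of the upper bound of Theorems \ref{th:creep} and \ref{th:gen}}\label{upper}

Throughout this section $\go\in\cG_N$ is fixed. The {\sl $k$-grid} of a window of length $n$ starting in column $i_0$ consists of the columns $i_j:=i_0+\lfloor jn/k\rfloor$, $0\le j\le k$. Its {\sl cells} are the intervals $[i_{j-1},i_j]$ and its {\sl blocks} are the intervals $[i_{j-1},i_{j+1}]$. A {\sl sweep} updates the $k-1$ blocks one after the other.

\subsection{Motion by curvature}

\begin{lemma}\label{sweep}
Let $(u,v)$ have length $n$ and slope $|s|\le s_0/4$. Let $k\ge2$, and suppose that
\[
r:=n/k\ge\ell^{90},\qquad\delta:=\ell^7k\,r^{\xi-1}\le s_0/16.
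\]
Suppose that $fm^2\le\ell w(m)$ for the lengths $m$ of the blocks. Let $T'$ bound the mixing time of every window over a block whose slope is within $\delta$ of $s$ and whose end points are within $2n$ of the chord of $(u,v)$. Perform $n$ sweeps, updating each block for a time $NT'$. Then, for any initial path, with probability at least $1-1/N$ all the $S_{i_j}$ end within distance $\delta n$ of the chord.
\end{lemma}

\begin{proof}
Let $p(i)$ be the height of the chord in column $i$ minus $\frac\delta{2n}(i-i_0)(i_k-i)$. Initially $S_{i_j}\ge p(i_j)-h$ for all $j$, with $h=n$. We claim that, as long as $h\ge1$, one sweep replaces $h$ by $h-1$.

Consider the update of $[i_{j-1},i_{j+1}]$. By monotonicity we may replace the end points by the lowest sites at or above $p(i_{j\pm1})-h$, and the initial path by the lowest path between them. The resulting window has slope within $\delta$ of $s$, so it mixes in time $T'$. In column $i_j$, its chord lies above $p(i_j)-h$ by at least
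\[
\frac\delta{2n}(r-1)^2\ge\tfrac14\ell^7r^\xi\ge W(3r)+1.
\]
By Lemma \ref{conf}(iii), the update ends with $S_{i_j}\ge p(i_j)-h+1$, except with probability $e^{-\ell^2}+2^{-N}$. It does not change the other grid columns. This proves the claim, and after $n$ sweeps $S_{i_j}\ge p(i_j)$ for all $j$. The upper bound on $S_{i_j}$ is proved in the same way.
\end{proof}

\subsection{The mixing time of a window}
We call a window of length $n$ {\sl admissible} if its end points have heights at most $N^2-20n$ in absolute value, and if either $n\le\ell^{100}$ or its slope satisfies $|s|\le s_0/8+n^{-1/8}$.

\begin{proposition}\label{window}
If $(u,v)$ is admissible, has length $n$, and $fn^2\le\ell w(n)$, then
\[
\log T^f(u,v)\le2\ell^{203}+C\ell^{17}n^\chi.
\]
\end{proposition}

\begin{proof}
Suppose first that $n\le\ell^{100}$. The highest path is reached from any other by at most $n^2$ upward flips, each of which has rate at least $\frac12e^{-2\ell^2}$. It is thus occupied at time one with probability at least $e^{-3n^2\ell^2}$. Lemma \ref{doeblin} gives $\log T^f(u,v)\le\ell^{203}$.

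Now let $n>\ell^{100}$. Let $T'$ be the largest mixing time of an admissible window of length at most $0.7n$. Such windows satisfy the condition on $f$. We use the $3$-grid, for which $\delta\le C\ell^7n^{-1/4}=o(n^{-1/8})$. Consequently every window over a cell or a block, with slope within $4\delta$ of $s$ and end points within $2n$ of the chord, is admissible.

Let $z$ be a site of column $i_1$ closest to the chord. Consider the following schedule, in which every update lasts $NT'$.
\begin{itemize}
\item[(a)] Perform $n$ sweeps. By Lemma \ref{sweep}, with probability at least $1/2$ both $S_{i_1}$ and $S_{i_2}$ end within $\delta n\le C\ell^7n^\xi$ of the chord.
\item[(b)] Update $[i_0,i_2]$. By Lemma \ref{conf}(iv), the path then passes through $z$ with conditional probability at least $\exp(-\ell^{17}n^\chi)-2^{-N}$.
\item[(c)] Update $[i_0,i_1]$ and then $[i_1,i_3]$. If the path passed through $z$, its final law is within $2^{1-N}$ of $\pi^f_{u,v}(\,\cdot\mid z\in S)$.
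\end{itemize}
Lemma \ref{doeblin} applies with $q=\frac14\exp(-\ell^{17}n^\chi)$ and gives
\[
\log T^f(u,v)\le\log T'+\ell^{17}n^\chi+3\ell.
\]
We iterate this at most $C\ell$ times and sum the geometric series.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the upper bound in \eqref{main}]
Set $\rho:=\ell^{100}F^{-1/(2-\xi)}$. Then $\rho\ge\ell^{99}$ and $\rho^\chi\le\ell^{50}F^{-\mu}$, so it suffices to prove that $\log\tau_N(f,y)\le\ell^C\rho^\chi$. By monotonicity we are free to decrease the force.

If $\rho\ge N/4$, we take the force to be zero. By Lemma \ref{conf}(iv), $\pi_N(S_{N/2}\ge0)\ge\exp(-\ell^{17}N^\chi)$. Looking at the dynamics at multiples of $NT_N$ and using Proposition \ref{window}, we get $\log\tau_N\le\ell^CN^\chi$ with high probability.

Otherwise, choose $k\ge4$ such that $r:=N/k\in[\rho,2\rho)$. Then $r^{\xi-2}\le\ell^{-100}F$, so that $yN^{-2}\ge F/3$ or $f\ge F/3$. Let $T'=\exp(\ell^C\rho^\chi)$ be the bound given by Proposition \ref{window} for the blocks of the $k$-grid. We perform $N$ sweeps with updates of duration $NT'$, which takes a time at most $N^3T'$. By censoring, it suffices to show that $S_{N/2}\ge-y$ at the end with high probability. We may take $k$ to be a power of two, so that $N/2$ is a grid column.

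If $yN^{-2}\ge F/3$, we take the force to be zero and apply Lemma \ref{sweep}. This works because $\delta N=\ell^7N^2r^{\xi-2}\le3\ell^{-93}y$.

If $f\ge F/3$, we decrease the force to $\ell^{19/4}r^{\xi-2}$. Lemma \ref{push} then applies to the blocks. Suppose that $S_{i_j}\ge-h$ for all $j$, with $1\le h\le N$. When a block is updated, we may lower its end points to the lowest sites at or above $-h$. By Lemma \ref{push}, its central grid column ends at height at least $-h+1$, except with probability $3e^{-\ell^2}$. After $N$ sweeps, all the $S_{i_j}$ are thus nonnegative with high probability.
\end{proof}

\section{Proof of the lower bound of Theorems \ref{th:creep} and \ref{th:gen}}\label{lower}

The polymer can start to advance anywhere along its length, so we need a barrier in every block. We first show that the free energy of a block, as a function of the height of its middle point, has a large drop with overwhelming probability. We then place the ceiling at the bottom of these drops. In this section
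\[
K:=\exp\big((\log\ell)^{5/2}\big).
\]

\subsection{Finding a drop}

\begin{proposition}\label{drop}
Let $K^2\le r\le N$ and $B:=(r/K)^\chi$. Let $(u,z)$ and $(z,v)$ be windows with lengths in $[r-1,r+1]$, whose slopes satisfy $|s_\pm|\le s_0/8$ and $|s_+-s_-|\le r^{\xi-1}$. Write $z=(i,x_0)$ and
\[
M(x):=L(u,(i,x))+L((i,x),v).
\]
With $Q$-probability at least $1-Ce^{-c\ell^2}$, there are heights $x_0-r^\xi\le x'<x\le x_0$ such that $M(x')\ge M(x)+2B$.
\end{proposition}

\begin{proof}
Let $m:=\lfloor r/K\rfloor$. Below, $x$ ranges over the heights of the sites of column $i$ in $[x_0-r^\xi,x_0]$, and $z_x:=(i,x)$. By (H1) and the bound on $|s_+-s_-|$, the contribution of $g$ to $M(x)$ has derivative $O(r^{\xi-1})$. Hence
\begin{equation}\label{osc}
\max M-\min M\le C\ell^2r^\chi\qquad\text{on }\cG_N.
\end{equation}

\medskip
\noindent{\sl Step 1: localization near column $i$.} We use a dyadic argument, as in \cite{BSaS}. Work on $\cG_N$ and under $\pi_{z_x,v}$. Let $n$ be the length of this window, $m_j:=\min(2^jm,n)$ and $\sigma_j:=(S_{i+m_j}-x)/m_j$. The last $\sigma_j$ is within $2r^{\xi-1}$ of $s_+$. Given $\sigma_{j+1}\in[-s_0/2,s_0/2]$, Lemma \ref{conf}(i) shows that $|\sigma_j-\sigma_{j+1}|\le w(m_{j+1})/m_j$ except with probability $e^{-c\ell^8}$. These bounds add up to at most $Cw(m)/m=o(1)$. By downward induction on $j$, there is a constant $C_1$ such that both of the following hold with probability at least $1/2$:
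\begin{itemize}
\item the path passes through the set $I_x$ of sites of column $i+m$ that are within $C_1w(m)$ of the height $x+ms_+$;
\item on $[i,i+m]$, it stays within $w(m)$ of its own chord.
\end{itemize}
For a window of length $m$, let $\tilde L$ be the free energy of the paths with $\|S\|\le w(m)$. Define
\[
X^+(x):=\log\sum_{z'\in I_x}e^{\tilde L(z_x,z')+L(z',v)},\qquad
b^+(x):=\max_{z'\in I_x}\big[mg(s(z_x,z'))+L(z',v)\big].
\]
Define $X^-$ and $b^-$ symmetrically on the left of column $i$. Set $X:=X^-+X^+$ and $b:=b^-+b^+$. On $\cG_N$ we have $L-1\le\tilde L\le L$ for the windows involved, and therefore
\begin{equation}\label{Xb}
|M(x)-X(x)|\le2,\qquad|X(x)-b(x)|\le C\ell^2m^\chi.
\end{equation}

Let $\cF$ be generated by the environment outside the columns $(i-m,i+m]$. Then $b$ is $\cF$-measurable. Fix heights $x_1<\dots<x_J$ spaced by $2\lceil(C_1+2)w(m)\rceil$, with $J\ge cK^\xi\ell^{-4}$. Given $\cF$, the $2J$ variables $X^\pm(x_j)$ depend on disjoint sets of sites, so they are independent.

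\medskip
\noindent{\sl Step 2: each $X(x)$ fluctuates, whatever happens outside.} Let $h:=C_2m^\chi\log\ell$, where $C_2$ is a large constant. We claim that
\begin{equation}\label{anti}
Q\{X(x)\le b(x)+h\mid\cF\}\ge\tfrac12,\qquad Q\{X(x)\ge b(x)+4h\mid\cF\}\ge q:=e^{-C(\log\ell)^2}.
\end{equation}
We have $X^+(x)\le b^+(x)+\ell+\max_{z'\in I_x}\Delta(z_x,z')$. Cover $I_x$ by $C\ell^4$ intervals of length $m^\xi$. By Lemma \ref{chain}, $X^+\le b^++h/2$ with conditional probability at least $3/4$. The same holds for $X^-$, and the first bound follows.

For the second bound, let $z'$ be the $\cF$-measurable site that attains $b^+(x)$. As in \cite{GH}, we concatenate favorable pieces. Cut $(z_x,z')$ into $k$ windows of almost equal lengths, with end points as close as possible to the chord. By (H3), independence and superadditivity, with conditional probability at least $c^k$ we have
\[
\Delta(z_x,z')\ge ck^{1-\chi}m^\chi-Ck.
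\]
Since $\chi\le1/2$, this exceeds $2h+1$ for $k=\lceil C(\log\ell)^2\rceil$. For a fixed $z'$, the event $\tilde L(z_x,z')<L(z_x,z')-1$ is independent of $\cF$. By Lemma \ref{GN} its probability is at most $e^{-c\ell^2}$, which is negligible compared to $c^k$. Hence $X^+\ge b^++2h$ with conditional probability at least $c^k/2$. The same holds independently for $X^-$, and \eqref{anti} is proved.

\medskip
\noindent{\sl Step 3: conclusion.} By \eqref{osc} and \eqref{Xb}, $\cG_N$ is contained in the $\cF$-measurable event that all the $b(x_j)$ lie in an interval of length $C\ell^2r^\chi\le C\ell^2K^\chi h$. On the latter event, some interval of length $h$ contains $b(x_j)$ for at least
\[
cK^{\xi-\chi}\ell^{-6}\ge K^{1/5}
\]
indices $j$. Here we used $\xi-\chi\ge1/4$. Split these indices into a lower half and an upper half. We have $qK^{1/5}\ge\ell^3$. By \eqref{anti} and conditional independence, outside an event of probability $2e^{-\ell^2}$ there is $x'$ in the lower half with $X(x')\ge b(x')+4h$, and $x$ in the upper half with $X(x)\le b(x)+h$. On $\cG_N$ we then have $M(x')-M(x)\ge2h-4\ge2B$.
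\end{proof}

\subsection{The ceiling}

\begin{proof}[Proof of the lower bound in \eqref{main}]
The clock of column $N/2$ must ring at least $N/8$ times before $\tau_N$, so $\log\tau_N\ge1$ with high probability. We may thus assume that $F^{-\mu}\ge e^{(\log\ell)^3}$. Choose a power of two $k\ge2$ such that $r:=N/k$ satisfies
\begin{equation}\label{rlow}
\tfrac12(KF)^{-1/(2-\xi)}<r\le(KF)^{-1/(2-\xi)}.
\end{equation}
This is possible because $F\ge N^{\xi-2}$. Then $F\le r^{\xi-2}/K$ and $r\ge K^2$. Moreover $B:=(r/K)^\chi$ satisfies $B\ge K^\chi$ and $B\ge cF^{-\mu}/K$.

Let $p(i):=-4(y+1)\,i(N-i)/N^2$. Let $a_j$ be the highest site at or below $p$ in the column $i_j$ of the $k$-grid. The windows $(a_{j-1},a_j)$ have slopes at most $s_0/8$ in absolute value, and consecutive slopes differ by at most $CFr+C/r\le r^{\xi-1}$. With high probability, $\cG_N$ holds and the conclusion of Proposition \ref{drop} holds for all the triples $(a_{j-1},a_j,a_{j+1})$. We fix such an environment, and we call $x_j'<x_j$ the heights provided by the proposition.

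We first check that the force does not destroy the drops. Up to a term independent of $x$, $\log\pi^f_{a_{j-1},a_{j+1}}(S_{i_j}=x)$ is the sum of $M(x)$, of $f$ times the area under the broken line through $(i_j,x)$, and of the terms $\log\pi(e^{fA})$ of the two cells. By Lemma \ref{conf}(ii), the terms involving $f$ vary by at most
\[
Cfr\,(w(r)+fr^2)+4\le C\ell^4r^\chi/K+4\le B
\]
as $x$ ranges over the interval of Proposition \ref{drop}. Hence
\begin{equation}\label{ratio}
\pi^f_{u,v}(S_{i_j}=x_j)\le e^{-B}\,\pi^f_{u,v}(S_{i_j}=x_j')
\end{equation}
for $(u,v)=(a_{j-1},a_{j+1})$. By \eqref{switch}, the inequality \eqref{ratio} remains true when $u$ and $v$ are lowered.

Define
\[
\cC:=\{S:\ S_{i_j}\le x_j\text{ for all }0<j<k\}.
\]
This set is decreasing, it contains the lowest path, and $S_{N/2}<-y$ on it. Let $\nu$ be the polymer measure with force $f$ conditioned on $\cC$. Under $\nu$, the path passes at or below $a_{j-1}$ and $a_{j+1}$. Conditioning on $S_{i_{j\pm1}}$ and using \eqref{ratio}, we obtain
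\[
\nu(S_{i_j}=x_j)\le e^{-B}.
\]

The dynamics in which the moves leaving $\cC$ are rejected is reversible for $\nu$. Start both it and the full dynamics from $\nu$. They agree until the clock of some $i_j$ rings while $S_{i_j}=x_j$. By stationarity, this happens before time $t$ with probability at most $tke^{-B}$. By monotonicity, the dynamics started from the lowest path stays in $\cC$ at least as long. Hence $\tau_N(f,y)\ge e^{B/2}$ with probability at least $1-Ne^{-B/2}=1-o(1)$. This concludes the proof, since $B/2\ge e^{-(\log\ell)^3}F^{-\mu}$.
\end{proof}

The lower bound in Theorem \ref{th:gen}(ii) follows by taking $f=y=0$, so that $F^{-\mu}=N^\chi$. With high probability, the dynamics started from the lowest path has $S_{N/2}<0$ until time $e^{B/2}$. By reflection, the one started from the highest path has $S_{N/2}>0$ until then. So they cannot both be within $1/4$ of equilibrium.

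\section{Proof of Theorem \ref{th:mix}}\label{sharp}

In this section we prove the tightness in Theorem \ref{th:gen}(ii), and Theorem \ref{th:gen}(iii). The force is zero, and $k$ always denotes a power of two. Let $k_1$ be the smallest power of two larger than $\ell^{30/\chi}$.

Let $\Gamma_k$ be the set of possible values $x=(S_{i_1},\dots,S_{i_{k-1}})$ of the path on the $k$-grid of $[0,N]$, and write $|x|:=\max_j|x_j|$. Two elements are neighbors if they differ by $2$ in a single coordinate. This makes $\Gamma_k$ a connected graph with at most $N^k$ vertices. Define
\begin{equation}\label{Ek}
E_k(x):=\log\pi_N(x)=\sum_{j=1}^k\big[r_j(g(s_j)-g(0))+\Delta_j\big]-\Delta((0,0),(N,0)),
\end{equation}
where $r_j$, $s_j$ and $\Delta_j$ are the length, the slope and the value of $\Delta$ of the window that $x$ forms over the $j$-th cell. Recalling \eqref{depth}, we set
\[
\cA_k:=\{x\in\Gamma_k:\ E_k(x)\ge-k^{10}N^\chi\},\qquad D_k:=\dep(E_k,\cA_k).
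\]
Let $x^*=x^*_k$ be a maximizer of $E_k$. Then $\pi_N(x^*)\ge N^{-k}$, and $x^*\in\cA_k$. By concatenating curves at $x^*$, we see that
\begin{equation}\label{Dstar}
D_k=\max_{x\in\cA_k}\big[E_k(x)-\Sigma_{E_k}(x,x^*)\big].
\end{equation}
On $\cG_N$, treating the cells with $|s_j|>s_0$ as in the proof of Lemma \ref{conf}(i), we get
\begin{equation}\label{rough}
E_k(x)\le-c\sum_jr_js_j^2+Ck\ell^6N^\chi\le-c|x|^2/N+Ck\ell^6N^\chi.
\end{equation}

\subsection{From the mixing time to the depth}

\begin{proposition}\label{TD}
On $\cG_N$, for all $2\le k\le k_1$,
\[
\dep(E_k,\Gamma_k)-2k\ell\ \le\ \log T_N\ \le\ D_{k_1}+N^\chi/\ell.
\]
\end{proposition}

\begin{proof}
Let $x,x'\in\Gamma_k$ and $\Sigma:=\Sigma_{E_k}(x,x')$, and suppose that $d:=E_k(x)\wedge E_k(x')-\Sigma>0$. Let $U$ be the connected component of $x$ in $\{E_k>\Sigma\}$, viewed as a set of paths. It does not contain $x'$, so the variance of $\mathbf 1_U$ is at least $\frac12e^{\Sigma+d}$. The outer neighbors of $U$ satisfy $E_k\le\Sigma$, so the Dirichlet form of $\mathbf 1_U$ is at most $kN^ke^\Sigma$. The spectral gap is thus at most $2kN^ke^{-d}$. The lower bound follows, since $T_N$ is at least $\log2$ divided by the gap \cite{LP}.

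We turn to the upper bound, and take $k=k_1$. By Proposition \ref{window}, admissible windows over cells and blocks have mixing time at most $T':=\exp(N^\chi/\ell^2)$. The same proposition and the lower bound just proved give $D_k\le kN^\chi$. We use a schedule in three stages, in which every update lasts $NT'$.

(a) Perform $N$ sweeps. By Lemma \ref{sweep}, with probability at least $1/2$ we reach a grid configuration $x$ with $|x|\le\ell^7k^2(N/k)^\xi$. By \eqref{Ek}, it satisfies
\[
E_k(x)\ge-C\ell^{14}k^5N^\chi\ge-k^6N^\chi.
\]

(b) Update $M:=\lceil4N^{3k}e^{D_k}\rceil$ blocks, chosen independently and uniformly. Let $P$ be the chain on $\Gamma_k$ that resamples a uniformly chosen coordinate exactly. It is reversible for $\pi_N$. By \eqref{rough}, elements of $\cA_k$ satisfy $|x|\le k^7N^\xi$, so the windows they form over blocks are admissible. Stage (b) can thus be coupled with $P$ until the exit from $\cA_k$, with an error at most $M2^{-N}$. By stationarity, $P$ started from $x$ exits $\cA_k$ within $M$ steps with probability at most
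\[
M\pi_N(\cA_k^c)/\pi_N(x)\le MN^k\exp\big(-(k^{10}-k^6)N^\chi\big).
\]
Both errors are $o(N^{-k})$.

View $P$ as an electrical network with conductances $\pi_N(z)P(z,z')$. Let $z,z'$ be neighbors in $\Gamma_k$, and let $z''$ be the most likely configuration on the coordinate line that contains them. Then $P(z,z'')$ and $P(z',z'')$ are at least $1/(kN)$. The effective resistance therefore satisfies $\mathcal R(z,z')\le2kN/(\pi_N(z)\wedge\pi_N(z'))$. Summing along an optimal self-avoiding curve and using \eqref{Dstar}, we get
\[
\pi_N(z)\,\mathcal R(z,x^*)\le2kN^{k+1}e^{D_k}\qquad\text{for }z\in\cA_k.
\]
The left-hand side bounds the expected number of visits to $z$ before hitting $x^*$, from any starting point \cite{LP}. The expected time spent in $\cA_k$ before hitting $x^*$ is thus at most $M/4$. Hence $P$ started from $x$ hits $x^*$ within $M$ steps with probability at least $1/2$. As $P$ is an average of orthogonal projections, its spectrum is nonnegative, and $P^t(x^*,x^*)\ge\pi_N(x^*)\ge N^{-k}$ for all $t$. So stage (b) ends at $x^*$ with conditional probability at least $N^{-k}/3$.

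(c) Update the $k$ cells. If the grid configuration is $x^*$, the final law is within $k2^{-N}$ of $\pi_N(\,\cdot\mid x^*)$.

Lemma \ref{doeblin} with $q=N^{-k}/8$ gives $\log T_N\le D_k+\log T'+Ck\ell$, as required.
\end{proof}

\subsection{Coarse graining of the depth}
Fix a large power of two $k_0$, independent of $N$. Let $\cH(k_0)$ be the event that $\cG_N$ holds together with the following property. For all powers of two $k,h$ with $1\le k\le h$ and $k_0\le h\le k_1$, every window over a cell of the $k$-grid, with end points of height at most $h^7N^\xi$ in absolute value, satisfies
\begin{equation}\label{fine}
|\Delta|\le h^{\chi/2}(N/k)^\chi.
\end{equation}
These windows have slopes $o(1)$. For a given $h$, they are covered by at most $h^C$ pairs of intervals as in Lemma \ref{chain}. Hence
\begin{equation}\label{eta}
\limsup_{N\to\infty}Q(\cH(k_0)^c)\le\eta(k_0):=\sum_{h\ge k_0}h^Ce^{-ch^{\chi/2}},\qquad\lim_{k_0\to\infty}\eta(k_0)=0.
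\end{equation}

On $\cH(k_0)$ we have, for $2\le k\le k_1$,
\begin{align}
E_k(x)&\le-c|x|^2/N&&\text{if }|x|\ge(k\vee k_0)^7N^\xi,\label{far}\\
E_k(x)&\ge-Ck^2R^2N^\chi&&\text{if }k\ge k_0,\ |x|\le RN^\xi,\ 1\le R\le k^7.\label{near}
\end{align}
Indeed, \eqref{far} follows from \eqref{rough} when $|x|>k_1^7N^\xi$. Otherwise we use \eqref{fine} with the smallest $h$ such that $|x|\le h^7N^\xi$. The random terms in \eqref{Ek} then add up to at most $2h^2N^\chi$, whereas $|x|^2/N\ge(h/2)^{14}N^\chi$. For \eqref{near}, we use \eqref{fine} with $h=k$ and the bound $|s_j|\le CkRN^{\xi-1}$.

\begin{proposition}\label{refine}
On $\cH(k_0)$, for $k_0\le k<k_1$, we have $D_{2k}\le D_k+Ck^{-\chi/2}N^\chi$.
\end{proposition}

\begin{proof}
Write $E:=E_{2k}$, $x^*:=x^*_{2k}$ and $\gep:=k^{-\chi/2}N^\chi$. Note that $\gep\ge k\ell$. By \eqref{far}, the set $\{E\ge-(2k)^{11}N^\chi\}$ is contained in the box $\Lambda:=\{|x|\le(2k)^7N^\xi\}$.

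In $\Lambda$, as a function of one coordinate, $E$ is within $2\gep$ of a concave $C$-Lipschitz function, by \eqref{Ek} and \eqref{fine}. This has two consequences. First, $E$ differs by at most $5\gep$ between neighbors in $\Lambda$. Second, if $x,x'\in\Lambda$ differ in only one coordinate, then $E\ge E(x)\wedge E(x')-4\gep$ on the segment between them. We call the passage from $x$ to $x'$ a {\sl slide}.

Let $x\in\cA_{2k}$. We construct a curve from $x$ to $x^*$ in two steps.

\medskip
\noindent{\sl Step 1: reaching a local maximum.} Perform slides that strictly increase $E$ for as long as possible. This stays above $E(x)-4\gep$ and ends at a configuration $z$ with $E(z)\ge E(x)$, each coordinate of which is optimal given the others.

Let $d_j$ be the distance from $z_j$ to the chord between $z_{j-1}$ and $z_{j+1}$. Moving $z_j$ next to this chord does not increase $E$. By \eqref{curv}, this gives $cd_j^2k/N\le4\gep+C$, so $d_j\le CN^\xi$. Consecutive slopes of $z$ thus differ by at most $CkN^{\xi-1}$, and therefore $|z|\le Ck^2N^\xi$. The same bound holds for $x^*$.

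\medskip
\noindent{\sl Step 2: following a coarse curve.} Let $\bar z,\bar x^*\in\Gamma_k$ consist of the even coordinates of $z$ and $x^*$. Both have $E_k\ge E(x)$. By \eqref{near}, $E_k\ge-Ck^6N^\chi$ on the connected box of radius $Ck^2N^\xi$ which contains them. In particular they belong to $\cA_k$, and along an optimal curve $\gamma$ between them
\begin{equation}\label{gam}
E_k\ge\max\big(E(x)-D_k,\ -Ck^6N^\chi\big).
\end{equation}

Given $v\in\gamma$, call {\sl lift} of $v$ any element of $\Gamma_{2k}$ with even coordinates $v$ and optimal odd coordinates. A lift satisfies $E\ge E_k(v)-k\ell$, so it lies in $\Lambda$. The odd coordinates are conditionally independent given the even ones, so they can be optimized separately. Hence $z$ and $x^*$ are lifts of the end points of $\gamma$, and any two lifts of the same $v$ are joined by slides between lifts.

Let $v,v'$ be consecutive points of $\gamma$. Starting from a lift of $v$, move the even coordinate in which they differ. We remain in $\Lambda$ and lose at most $5\gep$. Then slide the two adjacent odd coordinates to optimal values. This produces a lift of $v'$. Each new lift again satisfies $E\ge E_k(v')-k\ell$, so the losses do not accumulate. By \eqref{gam}, we obtain a curve from $z$ to $x^*$ along which $E\ge E(x)-D_k-10\gep$. We conclude with \eqref{Dstar}.
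\end{proof}

We sum Proposition \ref{refine} over $k$, and note that $\cA_{k_0}\subset\{|x|\le k_0^7N^\xi\}$ by \eqref{far}. With Proposition \ref{TD}, we obtain on $\cH(k_0)$, for large $N$,
\begin{equation}\label{final}
\log T_N\le\dep\big(E_{k_0},\{|x|\le k_0^7N^\xi\}\big)+Ck_0^{-\chi/2}N^\chi.
\end{equation}
By \eqref{near}, the right-hand side is at most $Ck_0^{16}N^\chi$. In view of \eqref{eta}, this completes the proof of Theorem \ref{th:gen}(ii).

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{th:gen}(iii)]
Assume (H4), and define
\[
\cB^N_{k,R}:=\frac{\dep\big(E_k,\{|x|\le\kappa'RN^{2/3}\}\big)}{\kappa N^{1/3}},\qquad
\cB_{k,R}:=\dep\big(\cE_k,[-R,R]^{k-1}\big).
\]
We claim that $\cB^N_{k,R}\to\cB_{k,R}$ in law, jointly for finitely many pairs $(k,R)$. By (H4) and Skorokhod's theorem, we may assume that the rescaled $E_k$ converge locally uniformly to $\cE_k-\cL(0,0;0,1)$. Suppose that the curves in \eqref{depth} are confined to a box of rescaled radius $R'\ge R$. The depths then converge, because the limit is uniformly continuous on that box and continuous curves can be approximated by lattice curves.

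It remains to remove the confinement. In the limit it has no effect for large $R'$, because $\cE_k$ tends to $-\infty$ at infinity \cite{DOV}. For finite $N$, the minimum of $N^{-1/3}E_k$ over the box of rescaled radius $R$ is tight. By \eqref{far} and \eqref{eta}, optimal curves therefore stay in the larger box with a probability which is close to one for large $R'$, uniformly in large $N$. This proves the claim.

Let $R_0:=k_0^7/\kappa'$, and let $\mathcal I$ be a finite set of pairs $(k,R)$ containing $(k_0,R_0)$. By Proposition \ref{TD} and \eqref{final}, on $\cH(k_0)$,
\begin{equation}\label{sandwich}
\max_{(k,R)\in\mathcal I}\cB^N_{k,R}-o(1)\ \le\ \frac{\log T_N}{\kappa N^{1/3}}\ \le\ \cB^N_{k_0,R_0}+Ck_0^{-1/6}.
\end{equation}
Let $N\to\infty$ in the inequality between the two outer terms, and then let $\mathcal I$ increase. We find that
\[
\cB_{k_0,R_0}\le\cB\le\cB_{k_0,R_0}+Ck_0^{-1/6}
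\]
with probability at least $1-\eta(k_0)$. Hence $\cB$ is almost surely finite, and $\cB_{k_0,R_0}\to\cB$ in probability as $k_0\to\infty$. Together with \eqref{sandwich}, this proves \eqref{limit}.

Finally, if $\cB=0$, then $\cE_2$ is quasi-concave on $\R$, so it is monotone on some interval. But $\cE_2$ is the sum of two independent rescaled parabolic Airy processes \cite{DOV}. On compact intervals, its increments are therefore absolutely continuous with respect to those of a Brownian motion \cite{CH}. Brownian motion is monotone on no interval, so $\cB>0$ almost surely.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} G. Barraquand, I. Corwin and E. Dimitrov, {\it Fluctuations of the log-gamma polymer free energy with general parameters and slopes}, Probab. Theory Relat. Fields {\bf 181} (2021).

\bibitem{BSaS} R. Basu, S. Sarkar and A. Sly, {\it Coalescence of geodesics in exactly solvable models of last passage percolation}, J. Math. Phys. {\bf 60} (2019).

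\bibitem{BSS} R. Basu, T. Sepp\"al\"ainen and X. Shen, {\it Temporal correlation in the inverse-gamma polymer}, Commun. Math. Phys. {\bf 405} (2024).

\bibitem{BSiS} R. Basu, V. Sidoravicius and A. Sly, {\it Last passage percolation with a defect line and the solution of the slow bond problem}, arXiv:1408.3464.

\bibitem{BCT} Q. Berger, F. Caravenna and N. Turchi, {\it Strong disorder for Stochastic Heat Flow and 2D directed polymers}, arXiv:2508.02478.

\bibitem{BL} Q. Berger and H. Lacoin, {\it The high-temperature behavior for the directed polymer in dimension $1+2$}, Ann. Inst. H. Poincar\'e Probab. Stat. {\bf 53} (2017).

\bibitem{BN} Q. Berger and S. Nakajima, {\it Sharp behavior of the free energy for the two-dimensional directed polymer model}, arXiv:2605.30707.

\bibitem{CMT} P. Caputo, F. Martinelli and F.L. Toninelli, {\it Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach}, Commun. Math. Phys. {\bf 311} (2012).

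\bibitem{Co} F. Comets, {\it Directed polymers in random environments}, Lecture Notes in Mathematics {\bf 2175}, Springer (2017).

\bibitem{CV} F. Comets and V. Vargas, {\it Majorizing multiplicative cascades for directed polymers in random media}, ALEA {\bf 2} (2006) 267--277.

\bibitem{CH} I. Corwin and A. Hammond, {\it Brownian Gibbs property for Airy line ensembles}, Invent. Math. {\bf 195} (2014).

\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, {\it The directed landscape}, Acta Math. {\bf 229} (2022).

\bibitem{DDS} N. Dirr, P. Dondl and M. Scheutzow, {\it Pinning of interfaces in random media}, Interfaces Free Bound. {\bf 13} (2011).

\bibitem{GH} S. Ganguly and M. Hegde, {\it Optimal tail exponents in general last passage percolation via bootstrapping and geodesic geometry}, Probab. Theory Relat. Fields {\bf 186} (2023).

\bibitem{HS} R. Holley and D. Stroock, {\it Simulated annealing via Sobolev inequalities}, Commun. Math. Phys. {\bf 115} (1988).

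\bibitem{HH} D.A. Huse and C.L. Henley, {\it Pinning and roughening of domain walls in Ising systems due to random impurities}, Phys. Rev. Lett. {\bf 54} (1985) 2708--2711.

\bibitem{IV} L.B. Ioffe and V.M. Vinokur, {\it Dynamics of interfaces and dislocations in disordered media}, J. Phys. C {\bf 20} (1987).

\bibitem{L10} H. Lacoin, {\it New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Commun. Math. Phys. {\bf 294} (2010) 471--503.

\bibitem{L16} H. Lacoin, {\it Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion}, Ann. Probab. {\bf 44} (2016).

\bibitem{Lem} S. Lemerle, J. Ferr\'e, C. Chappert, V. Mathet, T. Giamarchi and P. Le Doussal, {\it Domain wall creep in an Ising ultrathin magnetic film}, Phys. Rev. Lett. {\bf 80} (1998).

\bibitem{LP} D.A. Levin and Y. Peres, {\it Markov chains and mixing times}, second edition, American Mathematical Society (2017).

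\bibitem{MDK} L.V. Mikheev, B. Drossel and M. Kardar, {\it Energy barriers to motion of flux lines in random media}, Phys. Rev. Lett. {\bf 75} (1995).

\bibitem{Nak} M. Nakashima, {\it Free energy of directed polymers in random environment in $1+1$-dimension at high temperature}, Electron. J. Probab. {\bf 24} (2019).

\bibitem{Nat} T. Nattermann, {\it Interface roughening in systems with quenched random impurities}, Europhys. Lett. {\bf 4} (1987).

\bibitem{PPR} R. Paul, S. Puri and H. Rieger, {\it Domain growth in random magnets}, Europhys. Lett. {\bf 68} (2004).

\bibitem{PW} Y. Peres and P. Winkler, {\it Can extra updates delay mixing?}, Commun. Math. Phys. {\bf 323} (2013).

\bibitem{Sep} T. Sepp\"al\"ainen, {\it Scaling for a one-dimensional directed polymer with boundary conditions}, Ann. Probab. {\bf 40} (2012) 19--73.

\bibitem{W} D.B. Wilson, {\it Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. {\bf 14} (2004).

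\bibitem{Z} X. Zhang, {\it Convergence from the log-gamma polymer to the directed landscape}, arXiv preprint (2025).

\end{thebibliography}
\end{document}
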